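# Breaking the 5/3 barrier for shortest cycle covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bermond, Jackson and Jaeger (1983) and Alon and Tarsi (1985) proved that every bridgeless graph with $m$ edges has a cycle cover of length at most $\frac53m$. We lower the coefficient: three cycles of total length at most $\frac{812}{495}m<1.6405\,m$ always suffice, and the same holds with arbitrary nonnegative edge weights. The proof constructs a nowhere-zero $\mathbb Z_{10}$-flow with restricted values on a perfect matching and rounds it at random to a $\mathbb Z_4$-flow with few zeros.

## 1. Introduction

Graphs are finite and may have loops and parallel edges. A *cycle* is a set of edges in which every vertex has even degree. A *cycle cover* of $G$ is a family of cycles whose union is $E(G)$, and its *length* is the sum of their sizes. Let $cc(G)$ be the minimum length of a cycle cover of a bridgeless graph $G$, and let $m=|E(G)|$.

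Alon and Tarsi [1] conjectured that $cc(G)\le\frac75m$. This would imply the cycle double cover conjecture [11], which was proved in 2026 (see [17]).

### Previous results

The bound $cc(G)\le\frac53m$ is due to Bermond, Jackson and Jaeger [3] and to Alon and Tarsi [1]. Fan [5] extended it to weighted graphs. To our knowledge, the best general bound since then is that of Song and Zhu [18],
$$cc(G)\le \tfrac53m-\tfrac1{42}\log_2m ,$$
which has the same leading coefficient.

Smaller coefficients were known in two settings.

* **Few vertices of degree two.** Following [7, 12, 13], Song and Zhu [18] proved $cc(G)<\frac{29}{18}m+\frac1{18}n_2$, where $n_2$ is the number of vertices of degree two. Lukoťka [14] proved $cc(G)\le\frac{212}{135}m$ for cubic graphs. Neither result lowers the coefficient $\frac53$ for heavily subdivided graphs or, equivalently, for weighted graphs.
* **Assuming an open conjecture.** Tutte's 3-flow conjecture would give $\frac{44}{27}\approx1.6296$ (Fan [6]). Tutte's 5-flow conjecture would give $\frac85$ [10], and the Berge–Fulkerson conjecture would give $\frac{22}{15}$ [8].

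### New results

We lower the coefficient unconditionally for all bridgeless graphs.

**Theorem 1.** *Let $G$ be a bridgeless graph and let $w:E(G)\to[0,\infty)$. Then $G$ has a cover by three cycles $D_1,D_2,D_3$ with*
$$w(D_1)+w(D_2)+w(D_3)\le\frac{812}{495}\,w(E(G)).$$
*In particular,*
$$cc(G)\le\frac{812}{495}m=\Big(\frac53-\frac{13}{495}\Big)m .$$

The saving over $\frac53m$ is linear in $m$, and it is more than 70% of the saving that Fan derived from the 3-flow conjecture. The $\frac75$ conjecture remains open, and the bounds above remain stronger for graphs with few vertices of degree two.

Call a cycle $F$ of $G$ *admissible* if $E(G)\setminus F$ contains no edge cut of size 1 or 3. Theorem 1 follows from a result on 4-flows.

**Theorem 2.** *Let $F$ be an admissible cycle of a graph $G$. There is a random $\mathbb Z_4$-flow on $G$ that never vanishes outside $F$, and that vanishes on each edge of $F$ with probability exactly $\frac{38}{165}$.*

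The classical averaging argument gives probability $\frac14$ here, which leads to $\frac53$. The key lemma of [18], conjectured by Fan [7], shows that the proportion of zeros on a circuit can be made strictly smaller than $\frac14$. For admissible cycles, Theorem 2 gives a fixed margin, since $\frac{38}{165}<0.2304$.

Theorem 2 in turn rests on the following existence theorem.

**Theorem 3.** *Let $F$ be an admissible cycle of a graph $G$. Then $G$ has a nowhere-zero $\mathbb Z_{10}$-flow whose values outside $F$ lie in $\{3,4,5,6,7\}$.*

The main tool for Theorem 3 is a recent approximation lemma of Jafari [9], which builds on a method of Alon, Bucić and Davies (see [9, Section 2]). We include a short proof of it. The idea that a flow better than a 4-flow on $G/F$ should give a shorter cover goes back to Fan [6].

### Notation

Fix an orientation of $G=(V,E)$. For $u\in\mathbb R^E$, the *boundary* $\partial u\in\mathbb R^V$ records outflow minus inflow at each vertex. Its entries sum to zero. An integer vector $u$ represents a $\mathbb Z_q$-flow exactly when $\partial u\in q\mathbb Z^V$.

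For $S\subseteq V$, the cut $\delta(S)$ is the set of edges with exactly one end in $S$. We write $x(A)=\sum_{a\in A}x(a)$.

## 2. Rounding and approximation

The first lemma is standard.

**Lemma 4.** *Let $u\in\mathbb R^E$ satisfy $\partial u\in\mathbb Z^V$. There is a random $k\in\mathbb Z^E$ such that $\partial k=\partial u$, $\mathbb E k=u$, and $k(e)\in\{\lfloor u(e)\rfloor,\lceil u(e)\rceil\}$ for every edge $e$.*

*Proof.* The oriented incidence matrix is totally unimodular. Hence the polytope
$$\{z\in\mathbb R^E:\ \partial z=\partial u,\ \lfloor u\rfloor\le z\le\lceil u\rceil\}$$
has integral vertices. Write $u$ as a convex combination of them. ∎

We call $k$ a *random rounding* of $u$. The distribution of each coordinate is determined by its mean. In particular,
$$\Pr[k(e)\equiv0 \pmod 4]=\max\{0,\ 1-\operatorname{dist}(u(e),4\mathbb Z)\}.\tag{1}$$

The next lemma is a weighted form of Jafari's approximation bound [9, Section 3]. The proof below uses maximum-entropy weights on spanning trees, as in [2], and a closest lattice vector.

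**Lemma 5.** *Let $G=(V,E)$ be a graph and let $x:E\to\mathbb Q_{\ge0}$. Suppose that for every partition of $V$ into $p$ nonempty parts, the edges joining different parts have total $x$-value at least $p-1$. Then for every $b\in\mathbb R^V$ with $b(V)\in\mathbb Z$ there is $d\in\mathbb R^E$ such that*
$$\partial d-b\in\mathbb Z^V\qquad\text{and}\qquad |d(e)|\le \tfrac12x(e)\quad\text{for all }e\in E.$$

*Proof.* We may assume that $G$ is loopless and $|V|\ge2$. Choose a positive integer $N$ with $Nx$ integral, and replace each edge $e$ by $Nx(e)$ parallel copies. Every partition into $p$ parts now has at least $N(p-1)$ crossing edges. By the theorem of Nash-Williams and Tutte [15, 19], this multigraph has $N$ edge-disjoint spanning trees. Averaging them gives a convex combination $y$ of incidence vectors of spanning trees of $G$, with $y\le x$.

Fix a vertex $r$. Let $\chi_e\in\mathbb Z^{V\setminus\{r\}}$ be the column of $e$ in the oriented incidence matrix with row $r$ deleted. For $\gamma\in\mathbb R^E$ put
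$$c_e=\exp\gamma(e),\qquad L=\sum_{e}c_e\chi_e\chi_e^{\mathsf T},\qquad \Phi(\gamma)=\log\det L-\langle y,\gamma\rangle .$$
The matrix $L$ is positive definite. By the matrix-tree theorem, $\det L=\sum_T\exp\gamma(T)$, where $T$ ranges over the spanning trees. Thus $\log\det L\ge\max_T\gamma(T)\ge\langle y,\gamma\rangle$, so $\Phi\ge0$.

It follows that $\Phi$ has points of arbitrarily small gradient. Indeed, for $\eta>0$, a minimiser of $\Phi(\gamma)+\eta\|\gamma\|^2$ satisfies $\|\nabla\Phi\|=2\eta\|\gamma\|\le2\sqrt{\eta\,\Phi(0)}$. The $e$-th coordinate of $\nabla\Phi$ is $c_e\chi_e^{\mathsf T}L^{-1}\chi_e-y(e)$. So, given $\varepsilon>0$, we may fix $\gamma$ with
$$c_e\,\chi_e^{\mathsf T}L^{-1}\chi_e\le x(e)+\varepsilon\qquad\text{for all }e.\tag{2}$$

Among the vectors $z\in b|_{V\setminus\{r\}}+\mathbb Z^{V\setminus\{r\}}$, choose one that minimises $z^{\mathsf T}L^{-1}z$. Comparing $z$ with $z+\chi_e$ and $z-\chi_e$ gives
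$$2\,|\chi_e^{\mathsf T}L^{-1}z|\le\chi_e^{\mathsf T}L^{-1}\chi_e .\tag{3}$$

Set $d(e)=c_e\chi_e^{\mathsf T}L^{-1}z$. Then $\sum_ed(e)\chi_e=z$, so $\partial d-b$ is integral at every vertex other than $r$. It is also integral at $r$, because its entries sum to the integer $-b(V)$. By (2) and (3), $|d(e)|\le\frac12(x(e)+\varepsilon)$.

Finally, let $\varepsilon\to0$ and take a convergent subsequence of the vectors $d$. The condition $\partial d-b\in\mathbb Z^V$ is closed, so the limit has the required properties. ∎

## 3. Proof of Theorem 3

Write $M=E\setminus F$. To *split off* two non-loop edges $av,vb$ is to replace them by a single edge $ab$, which is a loop if $a=b$. We do this only when both edges lie in $F$ or both lie in $M$, and we put the new edge in the same class.

The next lemma is a special case of Zhang's splitting lemma [20]. We give the short proof.

**Lemma 6.** *Let $F$ be admissible in a loopless graph $G$. Let $v$ be a vertex of degree four whose edges all lie in $M$. Then these edges can be split off in two pairs, and $v$ deleted, so that $F$ remains admissible.*

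*Proof.* Let the edges be $va_1,\dots,va_4$, where the $a_i$ need not be distinct. Consider only sets $X\subseteq V\setminus\{v\}$ with $\delta(X)\subseteq M$. This family is closed under unions, intersections and complements in $V\setminus\{v\}$.

Let $d(X)$ be the size of the cut of $X$ in $G-v$, and let $I(X)=\{i:a_i\in X\}$. Call $X$ *odd* if $|\delta_G(X)|=d(X)+|I(X)|$ is odd. This parity is additive over disjoint unions. For odd $X$, admissibility applied to $X$ and to $X\cup\{v\}$ gives
$$d(X)+\min\{|I(X)|,\,4-|I(X)|\}\ge5.\tag{4}$$

After splitting, the cut of $X$ has size $d(X)$ plus the number of split pairs that $X$ separates. Its parity is unchanged. By (4), it can have size 1 or 3 only if $I(X)$ is one of the two split pairs.

Suppose that both pairings $12|34$ and $13|24$ fail. Taking complements if necessary, we obtain odd sets $X,Y$ with
$$I(X)=\{1,2\},\qquad I(Y)=\{1,3\},\qquad d(X),d(Y)\le3.$$
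Either $X\cap Y$ and $X\cup Y$ are both odd, or $X\setminus Y$ and $Y\setminus X$ are both odd. Each of these four sets has $|I|\in\{1,3\}$, so by (4) the two odd ones each have $d\ge4$. This contradicts the standard cut inequalities
$$d(X\cap Y)+d(X\cup Y)\le d(X)+d(Y)\le 6,$$
$$d(X\setminus Y)+d(Y\setminus X)\le d(X)+d(Y)\le 6.$$
Hence one of the two pairings works. ∎

*Proof of Theorem 3.* Define
$$x(e)=\tfrac45\quad(e\in F),\qquad x(e)=\tfrac25\quad(e\in M).$$
We prove by induction on $|V|+|E|$ that there is $u\in\mathbb R^E$ with
$$\partial u\in\mathbb Z^V\qquad\text{and}\qquad \big|u(e)-\tfrac12\big|\le\tfrac12x(e)\quad\text{for all }e.\tag{5}$$
This statement does not depend on the orientation: on reversing $e$, replace $u(e)$ by $1-u(e)$.

A loop can be deleted and afterwards given the value $\frac12$. So assume that $G$ is loopless and nonempty. Choose an inclusion-minimal nonempty set $S\subseteq V$ with $x(\delta(S))<2$. Such a set exists because $\delta(V)=\emptyset$.

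**Case 1: $S=\{v\}$.** The number of $F$-edges at $v$ is even, and $F$ is admissible. Since $x(\delta(v))<2$, one of the following holds:

* $v$ is isolated;
* $v$ has exactly two edges, both in $F$ or both in $M$;
* $v$ has exactly four edges, all in $M$.

In the first case, delete $v$. In the second, split off its two edges and delete it; this preserves admissibility. In the third, apply Lemma 6. By induction, the smaller graph has a vector satisfying (5). Orient each split pair as a directed path along its replacement edge, and give both edges the value of that edge. This gives (5) for $G$.

**Case 2: $|S|\ge2$.** Identify $S$ to a single vertex and delete the edges inside $S$. Every cut of the resulting graph is a cut of $G$, so the remaining edges of $F$ form an admissible cycle. Apply induction, and extend the resulting vector to $u_0\in\mathbb R^E$ by giving each edge inside $S$ the value $\frac12$. Then $\partial u_0$ is integral outside $S$, so its sum over $S$ is an integer.

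Let $S_1,\dots,S_p$ be a partition of $S$ with $p\ge2$. By minimality, $x(\delta(S_i))\ge2$ for each $i$. The edges joining different parts therefore have total $x$-value
$$\frac12\Big(\sum_{i=1}^p x(\delta(S_i))-x(\delta(S))\Big)>p-1 .$$
Apply Lemma 5 to $G[S]$ with $b=-(\partial u_0)|_S$, and extend the resulting vector $d$ by zero. Then $u=u_0+d$ satisfies (5). This completes the induction.

The vector $10u$ has boundary in $10\mathbb Z^V$. Its values lie in $[1,9]$ on $F$ and in $[3,7]$ on $M$. By Lemma 4 there is an integer vector $f$ with
$$\partial f\in10\mathbb Z^V,\qquad 1\le f(e)\le9\quad(e\in F),\qquad 3\le f(e)\le7\quad(e\in M).\tag{6}$$
Reducing $f$ modulo 10 proves the theorem. ∎

## 4. Proof of Theorem 2

Orient $G$ so that $F$ is a union of edge-disjoint directed circuits. Its indicator vector then satisfies $\partial\mathbf 1_F=0$.

Let $f$ be any integer vector satisfying (6). We define three vectors $u_A,u_B,u_C$. Each will have the following two properties:
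$$\partial u\in4\mathbb Z^V,\qquad \operatorname{dist}(u(e),4\mathbb Z)\ge1\quad\text{for all }e\in M.\tag{7}$$
By Lemma 4 and (1), a random rounding of such a vector is a $\mathbb Z_4$-flow that never vanishes on $M$.

**Constructions A and B.** Put
$$u_A=\tfrac25\big(f-\tfrac12\mathbf 1_F\big),\qquad u_B=\tfrac25\big(f-\tfrac72\mathbf 1_F\big).$$
Both have boundary $\frac25\partial f\in4\mathbb Z^V$. On $M$ their values lie in $[\frac65,\frac{14}5]$. So (7) holds.

**Construction C.** The vector $\frac1{10}(f+3\cdot\mathbf 1_F)$ has integral boundary $\frac1{10}\partial f$. Let $j$ be a random rounding of this vector, and put
$$u_C=\tfrac13(f-10j).$$
Then $\partial u_C=0$. If $3\le f(e)\le7$, then $j(e)\in\{0,1\}$, whether $e$ lies in $F$ or in $M$. Hence $1\le|u_C(e)|\le\frac73$ for such edges. In particular (7) holds for every outcome of $j$.

**Probability of a zero on $F$.** Let $e\in F$ and $t=f(e)$. Let $p_A(t),p_B(t),p_C(t)$ be the probabilities that the rounded flow vanishes on $e$ in the three constructions.

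The values $p_A(t)$ and $p_B(t)$ are read directly from (1). We have just seen that $p_C(t)=0$ for $3\le t\le7$. The other four values of $p_C$ follow from (1) by conditioning on $j(e)$:

| $t$ | values of $u_C(e)$ | their probabilities | $p_C(t)$ |
|---|---|---|---|
| 1 | $\frac13,\ -3$ | $\frac6{10},\ \frac4{10}$ | $\frac6{10}\cdot\frac23=\frac{12}{30}$ |
| 2 | $\frac23,\ -\frac83$ | $\frac5{10},\ \frac5{10}$ | $\frac5{10}\cdot\frac13=\frac5{30}$ |
| 8 | $-\frac23,\ -4$ | $\frac9{10},\ \frac1{10}$ | $\frac9{10}\cdot\frac13+\frac1{10}=\frac{12}{30}$ |
| 9 | $-\frac13,\ -\frac{11}3$ | $\frac8{10},\ \frac2{10}$ | $\frac23=\frac{20}{30}$ |

Now use Constructions A, B and C with probabilities $\frac2{33}$, $\frac{19}{33}$ and $\frac{12}{33}$. The probability of a zero on $e$ becomes
$$p(t)=\frac{2p_A(t)+19p_B(t)+12p_C(t)}{33}.$$
The values are as follows.

| $t$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
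|---|---|---|---|---|---|---|---|---|---|
| $30\,p_A(t)$ | 24 | 12 | 0 | 0 | 0 | 0 | 0 | 0 | 12 |
| $30\,p_B(t)$ | 0 | 12 | 24 | 24 | 12 | 0 | 0 | 0 | 0 |
| $30\,p_C(t)$ | 12 | 5 | 0 | 0 | 0 | 0 | 0 | 12 | 20 |
| $990\,p(t)$ | 192 | 312 | 456 | 456 | 228 | 0 | 0 | 144 | 264 |

The last row shows that
$$p(t)+p(10-t)=\frac{456}{990}\qquad\text{for }t=1,\dots,9 .$$

The vector $e\mapsto10-f(e)$ also satisfies (6). Choose between it and $f$ by a fair coin, and then apply the mixture above. The resulting random $\mathbb Z_4$-flow never vanishes on $M$. It vanishes on each edge of $F$ with probability $\frac{228}{990}=\frac{38}{165}$. ∎

## 5. Proof of Theorem 1

We use the standard passage from a 4-flow to a cover by three cycles, as in [7, 18].

**Lemma 7.** *Let $F$ be a cycle of $G$, and suppose that some $\mathbb Z_4$-flow has zero set $Z\subseteq F$. Then there are three cycles that together cover each edge of $F\setminus Z$ once, each edge outside $F$ twice, and each edge of $Z$ three times.*

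*Proof.* Represent the flow by an integer vector $k$ with $\partial k\in4\mathbb Z^V$. The edges on which $k$ is odd form a cycle $C_1$. Choose $h$ with $\partial h=0$ that takes values $\pm1$ on $C_1$ and $0$ elsewhere.

The integer vector $(k-h)/2$ has even boundary, so the edges on which it is odd form a cycle $C_2$. An edge outside $C_1$ lies in $C_2$ exactly when $k(e)\equiv2\pmod4$. Hence $C_1\cup C_2=E\setminus Z$.

Put $C_3=C_1\triangle C_2$. Each edge outside $Z$ lies in exactly two of $C_1,C_2,C_3$, and each edge of $Z$ lies in none. The cycles $F\triangle C_1$, $F\triangle C_2$ and $F\triangle C_3$ are as required. ∎

*Proof of Theorem 1.* We first reduce to cubic graphs. Delete isolated vertices. Replace each remaining vertex $v$ by a circuit of length $\deg(v)$, and attach the edge-ends at $v$ to distinct vertices of this circuit. (A circuit of length two is a pair of parallel edges.) Give the new edges weight zero. The resulting graph is cubic and bridgeless, and each of its cycles restricts to a cycle of $G$. So we may assume that $G$ is cubic.

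By Edmonds' perfect matching polytope theorem [4], a bridgeless cubic graph has a random perfect matching $M$ with $\Pr[e\in M]=\frac13$ for every edge $e$. Each side of a 3-edge cut has an odd number of vertices, so $M$ contains at least one edge of the cut. It contains one on average, and therefore exactly one in every outcome of positive probability. Since $G$ also has no bridge, the 2-factor $F=E\setminus M$ is admissible.

Given $F$, take the random flow of Theorem 2 and apply Lemma 7. This produces a random cover $D_1,D_2,D_3$. The expected number of these cycles containing any fixed edge is
$$\frac13\cdot2+\frac23\Big(1+2\cdot\frac{38}{165}\Big)=\frac{812}{495}.$$
The expected weight of the cover is therefore $\frac{812}{495}w(E)$, and some outcome has weight at most this. ∎

The random cover does not depend on $w$. In every bridgeless graph it covers each edge once, twice or three times with probabilities $\frac{254}{495}$, $\frac{165}{495}$ and $\frac{76}{495}$, respectively.

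## References

1. N. Alon and M. Tarsi, Covering multigraphs by simple circuits, *SIAM J. Algebraic Discrete Methods* 6 (1985), 345–350.
2. A. Asadpour, M. X. Goemans, A. Mądry, S. Oveis Gharan and A. Saberi, An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem, *Oper. Res.* 65 (2017), 1043–1061.
3. J.-C. Bermond, B. Jackson and F. Jaeger, Shortest coverings of graphs with cycles, *J. Combin. Theory Ser. B* 35 (1983), 297–308.
4. J. Edmonds, Maximum matching and a polyhedron with 0,1-vertices, *J. Res. Nat. Bur. Standards* 69B (1965), 125–130.
5. G. Fan, Covering weighted graphs by even subgraphs, *J. Combin. Theory Ser. B* 49 (1990), 137–141.
6. G. Fan, Tutte's 3-flow conjecture and short cycle covers, *J. Combin. Theory Ser. B* 57 (1993), 36–43.
7. G. Fan, Integer 4-flows and cycle covers, *Combinatorica* 37 (2017), 1097–1112.
8. G. Fan and A. Raspaud, Fulkerson's conjecture and circuit covers, *J. Combin. Theory Ser. B* 61 (1994), 133–138.
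9. A. Jafari, The modular Nash–Williams theorem, arXiv:2610.07034.
10. U. Jamshy, A. Raspaud and M. Tarsi, Short circuit covers for regular matroids with a nowhere zero 5-flow, *J. Combin. Theory Ser. B* 43 (1987), 354–357.
11. U. Jamshy and M. Tarsi, Short cycle covers and the cycle double cover conjecture, *J. Combin. Theory Ser. B* 56 (1992), 197–204.
12. T. Kaiser, D. Král', B. Lidický, P. Nejedlý and R. Šámal, Short cycle covers of graphs with minimum degree three, *SIAM J. Discrete Math.* 24 (2010), 330–355.
13. A. Kompišová and R. Lukoťka, Short cycle covers of graphs with at most 77% vertices of degree two, *Electron. J. Combin.* 27(4) (2020), P4.31.
14. R. Lukoťka, Short cycle covers of cubic graphs and intersecting 5-circuits, arXiv:1901.10718.
15. C. St. J. A. Nash-Williams, Edge-disjoint spanning trees of finite graphs, *J. London Math. Soc.* 36 (1961), 445–450.
16. OpenAI, A proof of the cycle double cover conjecture, preprint, July 2026.
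17. S. Oum, A proof of the cycle double cover conjecture by OpenAI: An exposition, arXiv:2607.16356 (an account of [16]).
18. D. Song and X. Zhu, Bound on shortest cycle covers, arXiv:2412.20874.
19. W. T. Tutte, On the problem of decomposing a graph into $n$ connected factors, *J. London Math. Soc.* 36 (1961), 221–230.
20. C.-Q. Zhang, Circular flows of nearly Eulerian graphs and vertex-splitting, *J. Graph Theory* 40 (2002), 147–161.
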